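\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\Rw}{\mathit{Rw}}
\newcommand{\RO}{\mathit{RO}}
\newcommand{\FP}{\mathbb{P}}
\newcommand{\FQ}{\mathbb{Q}}
\newcommand{\FR}{\mathbb{R}}
\newcommand{\FA}{\mathbb{A}}
\newcommand{\res}{{\upharpoonright}}

\title{A model in which every compact space has few points and few open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Starting from large cardinals, we build a model of ZFC in which every infinite compact Hausdorff space $K$ satisfies $|K|\le 2^{c(K)t(K)}$, has exactly $2^{|D|}$ open sets for some discrete $D\subseteq K$, and has no more autohomeomorphisms than open sets. No restriction is placed on the cardinal invariants of $K$. So Fedorchuk's compact space has no ZFC analogue at any cardinal.

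It follows that ZFC does not prove the existence of an infinite Boolean algebra with more automorphisms than ideals, which answers a question from Monk's book \cite{Monk}. In the same model $|X|\le 2^{s(X)}$ holds for every Hausdorff $k$-space. This settles a problem of Dow and Juh\'asz \cite{DJ} for $k$-spaces, although not for all regular spaces. The proofs use a partition property of the cardinals $2^\theta$, which we arrange by means of forcing results of Foreman and Woodin and of Cummings and Shelah.
\end{abstract}

\section{Definitions and known facts}

We begin by fixing notation and listing the classical theorems that we need. All spaces are Hausdorff. We write $w$, $d$, $c$, $t$ and $s$ for weight, density, cellularity, tightness and spread, each taken to be at least $\omega$. The number of open subsets of $X$ is $o(X)$, and $\RO(X)$ is the algebra of regular open sets. Our general references are \cite{Juhasz} for topology and \cite{Kanamori} for set theory.

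\begin{definition}
A sequence $\langle x_i:i<\lambda\rangle$ in a space is {\bf free} if for each $i<\lambda$ the sets $\{x_j:j<i\}$ and $\{x_j:j\ge i\}$ have disjoint closures.
\end{definition}

The terms of a free sequence are distinct and form a discrete subspace.

\begin{definition}
$X$ is a {\bf $k$-space} if a subset of $X$ is closed whenever its intersection with each compact subspace is closed.
\end{definition}

Locally compact spaces, \v Cech-complete spaces and sequential spaces are all $k$-spaces. The following results may be found in \cite{Juhasz}.

\begin{fact}[Arhangel'skii, Shapirovskii]\label{compactfact}
Let $K$ be an infinite compact space.
\begin{enumerate}
\item $t(K)$ is the supremum of the cardinalities of the free sequences in $K$. In particular $t(K)\le s(K)$.
\item $w(K)\le |K|$ and $w(K)\le t(K)^{c(K)}$.
\item If $K$ is hereditarily normal then $|\RO(K)|\le 2^{c(K)}$.
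\end{enumerate}
\end{fact}

\begin{fact}[Hajnal, Juh\'asz]\label{HJfact}
Every space $X$ satisfies $d(X)\le 2^{s(X)}$. If $\mu$ is a singular strong limit cardinal and $|X|\ge\mu$, then $X$ has a discrete subspace of size $\mu$.
\end{fact}

\section{$\Rw(\lambda)$}

The partition property we use is a weak form of Rowbottom's theorem. It is weak enough to hold at a cardinal of the form $2^\theta$.

\begin{definition}
A function $f:[\lambda]^{<\omega}\to\lambda$ is {\bf regressive} if $f(u)<\min u$ whenever $u\ne\emptyset$ and $\min u>0$.
\end{definition}

\begin{definition}
$\Rw(\lambda)$ says that $\lambda$ is regular and uncountable, and that some infinite cardinal $\nu<\lambda$ has the following property. For every family $\mathcal F$ of at most $\lambda$ regressive functions there is a stationary $H\subseteq\lambda$ such that
\[
\forall f\in\mathcal F\ \ \exists\rho<\lambda\qquad
\bigl|\{f(u):u\in[H\setminus\rho]^{<\omega}\}\bigr|\le\nu .
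\]
\end{definition}

Two transitive models with the same subsets of $\lambda$ agree about $\Rw(\lambda)$. Note also that if $\Rw(\lambda)$ holds then each regressive function is bounded below $\lambda$ on $[H]^{<\omega}$ for some stationary $H$.

\begin{fact}\label{measfact}
If $\lambda$ is measurable then $\Rw(\lambda)$ holds.
\end{fact}

\begin{proof}
Fix a normal measure and regressive functions $f_\xi$ for $\xi<\lambda$. By Rowbottom's theorem and normality there are sets $H_\xi$ of measure one such that $f_\xi$ is constant on $[H_\xi]^n$ for each $n$. Their diagonal intersection serves as $H$, with $\nu=\omega$.
\end{proof}

The next proof is the one used in \cite{CS} for the free subset property.

\begin{fact}\label{ccfact}
$\Rw(\lambda)$ is preserved by $\mu^+$-c.c.\ forcing, for every infinite $\mu<\lambda$.
\end{fact}

\begin{proof}
Let $\nu$ witness $\Rw(\lambda)$, and let $\dot f_\xi$ for $\xi<\lambda$ be names for regressive functions. List the possible values of $\dot f_\xi(u)$ as $g_{\xi,\zeta}(u)$ for $\zeta<\mu$. Each $g_{\xi,\zeta}$ is regressive, so we get a stationary $H$ and ordinals $\rho_{\xi,\zeta}$ for these functions. Put $\rho_\xi=\sup_\zeta\rho_{\xi,\zeta}<\lambda$. Then $\dot f_\xi$ is forced to take at most $\nu\cdot\mu$ values on $[H\setminus\rho_\xi]^{<\omega}$. The chain condition keeps $\lambda$ regular and $H$ stationary.
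\end{proof}

\section{Building free sequences and discrete subspaces}

Throughout this section $\lambda$ is weakly inaccessible, $\lambda^{<\lambda}=\lambda$, and $\Rw(\lambda)$ holds. Both theorems of the section come from the following lemma.

\begin{lemma}\label{keylemma}
Let $K$ be a compact space with no free sequence of length $\lambda$. For each $\delta<\lambda$ let $A_\delta$ and $B_\delta$ be disjoint closed subsets of $K$. Then there are $\gamma<\lambda$ and a stationary set $H\subseteq\lambda$ of limit ordinals such that each point of $\bigcap_{\eta<\gamma}B_\eta$ lies in $A_\delta$ for only boundedly many $\delta\in H$.
\end{lemma}

\begin{proof}
Write $P_\beta=\bigcap_{\eta<\beta}B_\eta$, with $P_0=K$. For finite nonempty $u\subseteq\lambda$ write $A_u=\bigcap_{\delta\in u}A_\delta$. Let $f(u)$ be the least $\beta<\min u$ such that $P_\beta\cap A_u=\emptyset$, and let $f(u)=0$ if there is none. Choose a stationary set $H$ of nonzero limit ordinals and $\gamma<\lambda$ such that $f\le\gamma$ on $[H]^{<\omega}$. For finite nonempty $u\subseteq H$ we then have
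\begin{equation}\label{jump}
P_\gamma\cap A_u\ne\emptyset\ \Longrightarrow\ P_{\min u}\cap A_u\ne\emptyset .
\end{equation}
Indeed, suppose that the second set is empty. By compactness $P_\beta\cap A_u=\emptyset$ for some $\beta<\min u$, and the least such $\beta$ is $f(u)\le\gamma$.

Now suppose that $y\in P_\gamma$ and that $S=\{\delta\in H:y\in A_\delta\}$ is unbounded. Fix $\delta\in S$. If $u\subseteq S\setminus\delta$ is finite and nonempty then $P_{\min u}\subseteq P_\delta$, so $A_u$ meets $P_\delta$ by (\ref{jump}). Compactness gives a point
\[
y_\delta\in P_\delta\cap\bigcap\{A_\eta:\eta\in S,\ \eta\ge\delta\}.
\]
For $\eta,\delta\in S$ we have $y_\eta\in A_\delta$ when $\eta\le\delta$, and $y_\eta\in B_\delta$ when $\eta>\delta$. Let $\langle\delta_i:i<\lambda\rangle$ enumerate $S$ in increasing order. In the sequence $\langle y_{\delta_{i+1}}:i<\lambda\rangle$ the terms before the $i$th lie in $A_{\delta_i}$ and the others lie in $B_{\delta_i}$. So this sequence is free, a contradiction.
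\end{proof}

\begin{theorem}\label{sizethm}
If $K$ is compact, $w(K)\le\lambda$ and $K$ has no free sequence of length $\lambda$, then $|K|\le\lambda$.
\end{theorem}

\begin{proof}
Fix a base of size at most $\lambda$. Choose $Y\subseteq K$ of size at most $\lambda$ which meets every nonempty intersection of fewer than $\lambda$ basic open sets. We show that each $x\in K$ is the limit of a convergent sequence from $Y$ of length less than $\lambda$. There are at most $\lambda$ such sequences and limits are unique, so this suffices.

List the basic neighbourhoods of $x$ as $\langle V_\eta:\eta<\lambda\rangle$, allowing repetitions, and pick $x_\alpha\in Y\cap\bigcap_{\eta\le\alpha}V_\eta$. Then $\langle x_\alpha:\alpha<\lambda\rangle$ converges to $x$. Suppose that no proper initial segment of limit length does so. For each nonzero limit $\delta<\lambda$ take an open $U_\delta\ni x$ such that $x_\alpha\notin U_\delta$ for cofinally many $\alpha<\delta$. Let $A_\delta=K\setminus U_\delta$, and let $B_\delta\subseteq U_\delta$ be a closed neighbourhood of $x$. For other $\delta$ let $A_\delta=\emptyset$ and $B_\delta=K$.

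Take $\gamma$ and $H$ from Lemma \ref{keylemma}. Since $\lambda$ is regular there is $\beta<\lambda$ such that $x_\alpha\in\bigcap_{\eta<\gamma}B_\eta$ for all $\alpha\ge\beta$. For each $\delta\in H$ above $\beta$ there is $\alpha\in[\beta,\delta)$ with $x_\alpha\in A_\delta$. By Fodor's lemma a single $\alpha$ works for stationarily many $\delta\in H$. This contradicts the choice of $\gamma$ and $H$.
\end{proof}

In the next theorem we allow $s(K)=\lambda$, provided that the supremum is not attained.

\begin{theorem}\label{openthm}
Let $K$ be a compact space with no discrete subspace of size $\lambda$. Then $o(K)\le\lambda$, $c(K)<\lambda$, and $K$ has at most $\lambda$ autohomeomorphisms.
\end{theorem}

\begin{proof}
We divide the argument into four claims.

\begin{claim}\label{lindclaim}
Every family of open subsets of $K$ has a subfamily of size less than $\lambda$ with the same union.
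\end{claim}

\begin{proof}
Otherwise there are open sets $U_\delta$ and points $x_\delta\in U_\delta\setminus\bigcup_{\eta<\delta}U_\eta$ for $\delta<\lambda$. Let $A_\delta\subseteq U_\delta$ be a closed neighbourhood of $x_\delta$, and let $B_\delta=K\setminus U_\delta$. Free sequences are discrete, so Lemma \ref{keylemma} applies and gives $\gamma$ and $H$.

If $\eta\ge\gamma$ then $x_\eta\in\bigcap_{\zeta<\gamma}B_\zeta$, so $x_\eta\in A_\delta$ for only boundedly many $\delta\in H$. We may therefore build by recursion an unbounded $S\subseteq H\setminus\gamma$ such that $x_\eta\notin A_\delta$ whenever $\eta<\delta$ are in $S$. For $\eta>\delta$ we already know that $x_\eta\notin A_\delta$. Hence $\{x_\delta:\delta\in S\}$ is discrete, a contradiction.
\end{proof}

\begin{claim}\label{oclaim}
$o(K)\le\lambda$.
\end{claim}

\begin{proof}
This is the usual closing-off argument. For a large regular $\chi$ take $N\prec H_\chi$ of size $\lambda$ which contains $K$ and its topology, includes $\lambda$, and is closed under sequences of length less than $\lambda$. Suppose that $x\in K\setminus N$.

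Let $y\in K\cap N$. Applying Claim \ref{lindclaim} to the open sets whose closures miss $y$, we see that $\{y\}$ is the intersection of fewer than $\lambda$ open sets. Some such family is an element of $N$, and hence a subset of $N$. So there is an open $U_y\in N$ which contains $y$ but not $x$. By Claim \ref{lindclaim} again, fewer than $\lambda$ of the sets $U_y$ cover $K\cap N$. This cover belongs to $N$, so by elementarity it covers $K$, although it misses $x$.

Thus $|K|\le\lambda$, and so $w(K)\le\lambda$. Each open set is a union of fewer than $\lambda$ basic open sets, which gives $o(K)\le\lambda^{<\lambda}=\lambda$.
\end{proof}

\begin{claim}\label{cellclaim}
$c(K)<\lambda$.
\end{claim}

\begin{proof}
Suppose not. By Claim \ref{oclaim} we can list the closed subspaces of cellularity less than $\lambda$ as $\langle F_\eta:\eta<\lambda\rangle$. A union of fewer than $\lambda$ of them still has cellularity less than $\lambda$, so for each $\delta<\lambda$ we may pick $z_\delta\in K\setminus\bigcup_{\eta\le\delta}F_\eta$.

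Consider the families $\mathcal U$ of pairwise disjoint, nonempty, relatively open subsets of some closed subspace of $K$. Each has size less than $\lambda$, so there are at most $\lambda$ of them. For each one fix an injective enumeration $\langle U_\zeta:\zeta<|\mathcal U|\rangle$. Define a regressive function $f_{\mathcal U}$ by setting $f_{\mathcal U}(\{\delta\})=\zeta$ if $\delta\ge|\mathcal U|$ and $z_\delta\in U_\zeta$, and letting all other values be $0$. Let $\nu$ and $H$ be given by $\Rw(\lambda)$ for these functions.

Let $F$ be the set of points all of whose neighbourhoods contain $z_\delta$ for unboundedly many $\delta\in H$. It is closed. By Claim \ref{lindclaim} and the regularity of $\lambda$, we have $z_\delta\in F$ for all large $\delta\in H$. So each nonempty relatively open subset of $F$ contains $z_\delta$ for unboundedly many $\delta\in H$. If $\mathcal U$ is a disjoint family of such sets, then $f_{\mathcal U}$ takes at least $|\mathcal U|$ values on every tail of $H$, and so $|\mathcal U|\le\nu$. Hence $F=F_\eta$ for some $\eta$. But then $z_\delta\notin F$ for all $\delta\ge\eta$, a contradiction.
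\end{proof}

The pressing-down argument in the last claim follows Shelah's method \cite{ShBA} for finding independent sets in Boolean algebras with a chain condition.

\begin{claim}\label{genclaim}
$\RO(K)$ is completely generated by fewer than $\lambda$ elements.
\end{claim}

\begin{proof}
Suppose not. We choose nonzero $b_\delta,d_\delta\in\RO(K)$ by recursion on $\delta<\lambda$. Let $\FA_\delta$ be the complete subalgebra generated by $\{b_\eta,d_\eta:\eta<\delta\}$. Take an element outside $\FA_\delta$, subtract from it the largest element of $\FA_\delta$ below it, and call the result $b_\delta$. Then $b_\delta\ne0$ and
\begin{equation}\label{thin}
a\in\FA_\delta,\ a\ne0\ \Longrightarrow\ a-b_\delta\ne0 .
\end{equation}
Choose $d_\delta\ne0$ with $\overline{d_\delta}\subseteq b_\delta$. Let $e_\delta$ be the least element of $\FA_\delta$ above $d_\delta$. Every nonzero element of $\FA_\delta$ below $e_\delta$ meets $d_\delta$.

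Let $\theta=c(K)^+$, which is less than $\lambda$ by Claim \ref{cellclaim}. Every supremum in $\RO(K)$ is the supremum of a subfamily of size less than $\theta$. So $\FA_\delta=\bigcup_{\gamma<\delta}\FA_\gamma$ whenever $\delta$ has cofinality $\theta$. By Fodor's lemma there are $\gamma<\lambda$ and a stationary $S\subseteq\lambda\setminus\gamma$ such that $e_\delta\in\FA_\gamma$ for all $\delta\in S$.

Let $\delta\in S$ and let $u\subseteq S\setminus\{\delta\}$ be finite. Start with $e_\delta$, and subtract in increasing order those $b_\eta$ with $\eta\in u$ and $\eta<\delta$. By (\ref{thin}) we are left with a nonzero element of $\FA_\delta$ below $e_\delta$. Its meet with $d_\delta$ is a nonzero element of $\FA_{\delta+1}$. Now subtract the remaining $b_\eta$ in increasing order, using (\ref{thin}) again. This shows that $d_\delta$ is not covered by $\{b_\eta:\eta\in u\}$.

By compactness there is a point $z_\delta\in\overline{d_\delta}\subseteq b_\delta$ which lies in no $b_\eta$ with $\eta\in S\setminus\{\delta\}$. So $\{z_\delta:\delta\in S\}$ is discrete, a contradiction.
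\end{proof}

An autohomeomorphism of $K$ is determined by the automorphism that it induces on $\RO(K)$, and this in turn is determined by its values on a set of complete generators. By Claims \ref{oclaim} and \ref{genclaim} there are at most $\lambda^{<\lambda}=\lambda$ possibilities.
\end{proof}

\section{Counting points, open sets and automorphisms}

We now assume that the hypotheses of the last section hold at every value of the continuum function, and draw conclusions about all compact spaces.

\begin{definition}[The principle $(\star)$]
We write $(\star)$ for the following three statements taken together.
\begin{enumerate}
\item[T1.] If $\theta$ is infinite and $\lambda=2^\theta$, then $\lambda$ is weakly inaccessible and $\lambda^{<\lambda}=\lambda$.
\item[T2.] $\Rw(2^\theta)$ holds for every infinite $\theta$.
\item[T3.] No cardinal is strongly inaccessible.
\end{enumerate}
\end{definition}

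\begin{theorem}\label{globalthm}
Assume $(\star)$, and let $K$ be an infinite compact space.
\begin{enumerate}
\item[(a)] $|K|\le2^{c(K)t(K)}$.
\item[(b)] $o(K)=2^{|D|}$ for some discrete $D\subseteq K$. In particular $|K|\le o(K)\le2^{s(K)}$.
\item[(c)] $K$ has at most $o(K)$ autohomeomorphisms.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a) let $\lambda=2^{c(K)t(K)}$. By Fact \ref{compactfact}, $w(K)\le\lambda$ and $K$ has no free sequence of length $\lambda$. Now apply Theorem \ref{sizethm}.

For (b) and (c) let $\alpha$ be least such that $K$ has no discrete subspace of size $\beth_\alpha$. As $K$ is infinite, $\alpha>0$. If $\alpha$ were a limit, then $|K|\ge\beth_\alpha$, and $\beth_\alpha$ would be a singular strong limit by T3. This is impossible by Fact \ref{HJfact}, so $\alpha=\beta+1$ for some $\beta$.

Let $D\subseteq K$ be discrete of size $\beth_\beta$, and let $\lambda=2^{|D|}=\beth_\alpha$. Every subset of $D$ is the trace of an open set, so $o(K)\ge\lambda$. Theorem \ref{openthm} gives the rest.
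\end{proof}

\begin{corollary}
Under $(\star)$, every hereditarily normal compact space satisfies $|K|\le o(K)\le2^{c(K)}$.
\end{corollary}

\begin{proof}
We may assume that $K$ is infinite. Take $D$ as in (b). For each $E\subseteq D$ the sets $E$ and $D\setminus E$ have disjoint open neighbourhoods, so $E$ is the trace on $D$ of a regular open set. Hence $o(K)=2^{|D|}\le|\RO(K)|\le2^{c(K)}$.
\end{proof}

\begin{corollary}\label{BAcor}
Under $(\star)$, an infinite Boolean algebra has no more automorphisms than ideals. An infinite interval algebra has no more endomorphisms than ideals.
\end{corollary}

\begin{proof}
The first statement is (c) for the Stone space $K$. For the second let $\lambda=o(K)$, as in the proof of Theorem \ref{globalthm}, so that $c(K)<\lambda$ by Theorem \ref{openthm}. Here $K$ is linearly ordered, so Kurepa's inequality gives $d(K)\le c(K)^+<\lambda$. There are thus at most $|K|^{d(K)}\le\lambda$ continuous maps from $K$ to itself.
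\end{proof}

Some hypothesis beyond ZFC is needed for these results. Using $\diamondsuit$, Fedorchuk \cite{Fed} built a hereditarily separable, hereditarily normal compact space of size $2^{2^\omega}$. If $V=L$ there is a Souslin tree with $\aleph_2$ automorphisms, and its tree algebra has only $\aleph_1$ ideals. Monk \cite{Monk} asked whether an algebra with more automorphisms than ideals can be found in ZFC; the problems on ideals and automorphisms are listed as open in \cite{Monk2}.

\section{General spaces}

The inequality $|X|\le2^{s(X)}$ goes back to a question of de Groot, and its countable case is well understood. For spaces of countable spread it was shown consistent by Szentmikl\'ossy \cite{Sz} in the compact case and by Todor\v cevi\'c \cite{Tod} in general. For compact spaces of countable tightness, Balogh's theorem \cite{Balogh} gives $|K|\le d(K)^\omega$ under PFA; see also Dow's work \cite{Dow} on the Cohen model.

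Less is known at all cardinals simultaneously. Shelah \cite{Sh918} has a model in which every regular space has hereditary Lindel\"of number at most $s(X)^{+3}$, which yields the inequality when $2^{s(X)}=2^{s(X)^{+3}}$. Dow and Juh\'asz \cite[Problem 2.10]{DJ} ask whether it can hold for all regular, or even all Hausdorff, spaces. We obtain it for all $k$-spaces.

\begin{theorem}\label{kthm}
Under $(\star)$, every $k$-space $X$ satisfies $|X|\le d(X)^{t(X)}$ and $|X|\le2^{s(X)}$.
\end{theorem}

\begin{proof}
Let $\theta$ be either $t(X)$ or $s(X)$. In both cases every compact subspace of $X$ has tightness at most $\theta$. If $|E|\le\theta$ and $\overline E$ is compact, then $c(\overline E)\le\theta$ as well, so $|\overline E|\le2^\theta$ by Theorem \ref{globalthm}(a).

Starting from a dense set and closing off in $\theta^+$ steps, we get a dense $A\subseteq X$ of size at most $d(X)^\theta$ such that $\overline E\subseteq A$ whenever $E\in[A]^{\le\theta}$ has compact closure. Let $C$ be compact and let $x\in\overline{A\cap C}$. Then $x\in\overline E\subseteq C$ for some $E\in[A\cap C]^{\le\theta}$, so $x\in A\cap C$. As $X$ is a $k$-space, $A$ is closed, and hence $A=X$.

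Thus $|X|\le d(X)^\theta$. When $\theta=s(X)$ this bound is $2^{s(X)}$, by Fact \ref{HJfact}.
\end{proof}

Theorem \ref{kthm} does not extend to all regular spaces. The last step in the construction of our model adds Cohen reals, and this creates a counterexample. Consistent examples of this kind were first forced by Hajnal and Juh\'asz.

\begin{fact}\label{cohenfact}
Let $\lambda=\lambda^{<\lambda}>\omega$. After adding $\lambda$ Cohen reals there is a zero-dimensional space of countable spread and of size greater than $2^\omega$.
\end{fact}

\begin{proof}
Let $T$ be the tree $2^{<\lambda}$ of the ground model $V$, and add $g:T\to2$ by finite conditions. For $f\in2^\lambda\cap V$ define $z_f\in2^\lambda$ by $z_f(\alpha)=g(f\res\alpha)$. By genericity the $z_f$ are distinct, so they form a subspace of the Cantor cube of size greater than $\lambda=2^\omega$.

Suppose that some condition forces an uncountable discrete subspace. Deciding its points and their isolating neighbourhoods, we get conditions $p_i$, branches $f_i$ and finite partial functions $\varepsilon_i$ for $i<\omega_1$, such that $p_i$ forces $\varepsilon_i\subseteq z_{f_i}$, while for $i\ne j$ every common extension of $p_i$ and $p_j$ forces $\varepsilon_i\not\subseteq z_{f_j}$. By extending and thinning out we may assume the following.
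\begin{itemize}
\item The domain $L_i$ of $\varepsilon_i$ is the set of levels met by $\operatorname{dom}p_i$, and $p_i(f_i\res\alpha)=\varepsilon_i(\alpha)$ for $\alpha\in L_i$.
\item The $L_i$ form a $\Delta$-system with root $L$, and the $\varepsilon_i$ agree on $L$.
\item The $p_i$ are pairwise compatible and have the same size $m$. In particular the $f_i$ are distinct.
\end{itemize}

By induction on $m$, a set of branches has at most $2^m$ members if each of them splits from the others at no more than $m$ levels. It follows that there are $i\ne j$ such that every node of $\operatorname{dom}p_i$ lying on $f_j$ also lies on $f_i$. For $\alpha\in L$ we have $p_j(f_j\res\alpha)=\varepsilon_i(\alpha)$. For $\alpha\in L_i\setminus L$ the node $f_j\res\alpha$ either equals $f_i\res\alpha$ or is outside $\operatorname{dom}(p_i\cup p_j)$. So some extension of $p_i\cup p_j$ forces $\varepsilon_i\subseteq z_{f_j}$, a contradiction.
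\end{proof}

\section{Forcing $(\star)$}

Foreman and Woodin \cite{FW} built a model of T1. Cummings and Shelah \cite{CS} modified their construction, taking some of the Cohen posets from an inner model, so that every $2^\theta$ has a free subset property. We quote two structural facts from that work and show that they also give T2.

\begin{definition}[\cite{CS}]
Let $\alpha<\kappa$ be cardinals and write $\alpha_n=\beth_n(\alpha)$. A poset $\FQ\subseteq V_\kappa$ {\bf witnesses that $(\alpha,\kappa)$ is sweet} if the following hold.
\begin{enumerate}
\item $\alpha$ is measurable, and each $\alpha_n$ with $n<6$ is weakly inaccessible and satisfies $\alpha_n^{<\alpha_n}=\alpha_n$.
\item For each cardinal $\eta$ with $\alpha_5<\eta\le\kappa$, the poset $\FQ_\eta=\FQ\cap V_\eta$ is a complete suborder of $\FQ$ of size $\eta^{<\alpha_5}$. It is ${<}\alpha_4$-directed closed and $\alpha_5^+$-c.c.,\footnote{The chain condition is printed as $\alpha_4^+$ in the preprint of \cite{CS}. The one proved and used there is $\alpha_5^+$.} it adds no sequence of ordinals of length less than $\alpha_5$, and it forces $2^{\alpha_5}\ge\eta$.
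\end{enumerate}
\end{definition}

\begin{definition}
Such a witness is {\bf strong} if each $\FQ_\eta$ forces $\Rw(\alpha_n)$ for all $n<6$.
\end{definition}

\begin{fact}[{\cite[Section 6]{CS}}]\label{prepfact}
Assume GCH and that there are six supercompact cardinals. Then some generic extension $W$ has a cardinal $\kappa$, posets $\FQ_\eta$ for the cardinals $\eta>\beth_5(\kappa)$, and an ultrapower embedding $j:W\to M$ with critical point $\kappa$, which satisfy the following. Here $\lambda_n=\beth_n^W(\kappa)$.
\begin{enumerate}
\item $M$ is closed under $\beth_{50}(\lambda_5)$-sequences in $W$.
\item Let $h\subseteq\FQ_\eta$ be generic over $W$ and let $n<6$. There are inner models $W'\subseteq W''$ of $W[h]$ such that $\lambda_n$ is supercompact in $W'$, $W''$ is a $\mu^+$-c.c.\ extension of $W'$ for some $\mu<\lambda_n$, and $W''$ has the same subsets of $\lambda_n$ as $W[h]$.
\item In a generic extension of $W$ there is an elementary $k:M\to N$, with $N$ transitive, which fixes each $\lambda_n$. With $\kappa^*=k(j(\kappa))$, the posets $\FQ_\eta$ for $\eta\le\kappa^*$ witness in $N$ that $(\kappa,\kappa^*)$ is sweet.
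\item If $\eta\le\kappa^*$ and $h\subseteq\FQ_\eta$ is generic over $N$, then $h$ is generic over $W$, and $N[h]$ and $W[h]$ have the same subsets of $\lambda_5$.
\end{enumerate}
\end{fact}

Clauses 2--4 are established inside proofs in \cite{CS}, so we say where to find them, in the notation of that paper. Clause 2 is shown in the three claims under K4. The pair $(W',W'')$ is $(V[\FP_{n,3}],V[\FP_{0,3}])$ for $n<4$, it is $(V[\FP_4],V[\FP_{0,4}])$ for $n=4$, and it is $(V_2[h],W[h])$ for $n=5$. Clauses 3 and 4 come from the proof that $(\kappa,j(\kappa))$ is sweet in $M$, where our $N$ is called $N^*$.

\begin{lemma}\label{stronglemma}
In $W$ let $E$ be the set of $\alpha<\kappa$ such that the sweetness of $(\alpha,\kappa)$ has a strong witness. Then $\kappa\in j(E)$.
\end{lemma}

\begin{proof}
By the elementarity of $k$ it is enough to show that the witness in clause 3 is strong in $N$. Let $h\subseteq\FQ_\eta$ be generic over $N$, and so over $W$. Given $n<6$, take $W'$ and $W''$ from clause 2. Then $\Rw(\lambda_n)$ holds in $W'$ by Fact \ref{measfact}, and in $W''$ by Fact \ref{ccfact}. The models $W''$, $W[h]$ and $N[h]$ have the same subsets of $\lambda_n$, so $\Rw(\lambda_n)$ holds in $N[h]$.
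\end{proof}

The second fact describes the Radin forcing of \cite{FW}, in the form given in \cite[Sections 5 and 7]{CS}.

\begin{fact}\label{radinfact}
Let $W$ and $j$ be as in Fact \ref{prepfact}. Suppose that $E\subseteq\kappa$, that $\kappa\in j(E)$, and that $\FQ^\alpha$ witnesses the sweetness of $(\alpha,\kappa)$ for each $\alpha\in E$. Then there is a generic extension $W[G]$ in which $\kappa$ is strongly inaccessible and there is a continuous increasing sequence $\langle\kappa_\xi:\xi<\kappa\rangle$ from $E$ with the properties below. We write
\[
\Lambda=\{\beth_n^W(\kappa_\xi):0<\xi<\kappa,\ n<6,\ \text{and $n>0$ if $\xi$ is a limit}\}.
\]
\begin{enumerate}
\item In $W[G]$ the members of $\Lambda$ are weakly inaccessible. If $\theta<\kappa_1$ then $2^\theta\le\kappa_1$, and if $\kappa_1\le\theta<\kappa$ then $2^\theta$ is the least member of $\Lambda$ above $\theta$.
\item For $0<\xi<\kappa$ let $\FR_\xi=\FQ^{\kappa_\xi}_{\kappa_{\xi+1}}$. There is $\FP_\xi\in W$ such that all bounded subsets of $\kappa_{\xi+1}$ in $W[G]$ lie in an intermediate extension of $W$ by $\FP_\xi\times\FR_\xi$.
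\item In $W$ the poset $\FP_\xi$ is $\kappa_\xi^+$-c.c.\ when $\xi$ is a limit, and $\beth_5(\kappa_\zeta)^+$-c.c.\ when $\xi=\zeta+1$.
\end{enumerate}
\end{fact}

In \cite{CS} the set $E$ consists of all $\alpha$ for which $(\alpha,\kappa)$ is sweet, and the witnesses are chosen arbitrarily. The version above follows. All the measures of the Radin forcing are derived from $j$, so they concentrate on objects whose associated cardinal is in $E$. We force below a condition whose measure one sets contain only such objects.

\begin{theorem}\label{modelthm}
If GCH holds and there are six supercompact cardinals, then some generic extension contains a transitive set model of ZFC $+$ $(\star)$.
\end{theorem}

\begin{proof}
Apply Fact \ref{radinfact} to the set $E$ of Lemma \ref{stronglemma}, choosing every witness $\FQ^\alpha$ to be strong.

Let $\lambda=\beth_n^W(\kappa_\xi)$ be as in the definition of $\Lambda$. As the witnesses are strong, $\Rw(\lambda)$ holds in $W^{\FR_\xi}$. The poset $\FP_\xi$ is $\mu^+$-c.c.\ in $W$, where $\mu=\kappa_\xi$ if $\xi$ is a limit and $\mu=\beth_5(\kappa_\zeta)<\kappa_\xi$ if $\xi=\zeta+1$. In both cases $\mu<\lambda$, and $\FR_\xi$ is closed under decreasing sequences of length at most $\mu$. By Easton's lemma $\FP_\xi$ is still $\mu^+$-c.c.\ in $W^{\FR_\xi}$. Fact \ref{ccfact} now gives $\Rw(\lambda)$ in the extension by $\FP_\xi\times\FR_\xi$. Since $\lambda<\kappa_{\xi+1}$, this extension has the same subsets of $\lambda$ as $W[G]$. So $\Rw(\lambda)$ holds in $W[G]$.

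Next add $\kappa_1$ Cohen reals to $W[G]$. Counting names shows that $2^\theta$ becomes $\kappa_1=\min\Lambda$ for all infinite $\theta<\kappa_1$, and is unchanged for $\theta\ge\kappa_1$. Thus for every infinite $\theta<\kappa$ the cardinal $2^\theta$ is the least member of $\Lambda$ above $\theta$. Each $\lambda\in\Lambda$ remains weakly inaccessible, so $\lambda^{<\lambda}=\lambda$, and $\Rw(\lambda)$ still holds by Fact \ref{ccfact}.

Finally let $\iota\le\kappa$ be the least strongly inaccessible cardinal of this extension. Its $V_\iota$ satisfies ZFC, T1, T2 and T3.
\end{proof}

\section{Conclusion}

Theorem \ref{modelthm} combines with Theorems \ref{globalthm} and \ref{kthm} and Corollary \ref{BAcor} to give our result.

\begin{theorem}[Main Theorem]
If ZFC $+$ GCH $+$ ``there are six supercompact cardinals'' is consistent, then ZFC is consistent with all of the following statements together.
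\begin{enumerate}
\item Every compact Hausdorff space $K$ satisfies $|K|\le2^{c(K)t(K)}$.
\item Every infinite compact Hausdorff space has a discrete subspace $D$ such that the space has exactly $2^{|D|}$ open sets and at most $2^{|D|}$ autohomeomorphisms.
\item Every Hausdorff $k$-space $X$ satisfies $|X|\le2^{s(X)}$ and $|X|\le d(X)^{t(X)}$.
\item Every infinite Boolean algebra has at least as many ideals as automorphisms.
\end{enumerate}
\end{theorem}

Each of the four statements fails if $V=L$, so each is independent of ZFC relative to these large cardinals.

The problem of Dow and Juh\'asz for arbitrary regular spaces remains open, and by Fact \ref{cohenfact} our model does not solve it. We also do not know whether the last statement can hold with endomorphisms in place of automorphisms.

\end{document}
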